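\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\epsilon}
\newcommand{\w}{\wedge}
\newcommand{\ot}{\otimes}
\newcommand{\R}{\mathbb R}
\newcommand{\Zt}{\mathbb Z_{(2)}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\imm}{imm}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Manifolds without 2-torsion]{Embeddings and immersions of manifolds without 2-torsion}
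\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Embeddings, immersions, complex projective space, complex cobordism}
\thanks{2020 {\it Mathematics Subject Classification}: 57R40, 57R42, 55N22, 55S35.}

\begin{abstract}
We prove that, for almost all $n$, every closed smooth $n$-manifold whose homology has no 2-torsion embeds in Euclidean space of dimension $2n-(2-o(1))\al(n)$, where $\al(n)$ is the binary digit sum of $n$. The saving is asymptotically twice that in Cohen's immersion theorem and in the embedding conjecture. Complex projective spaces show that the coefficient 2 is optimal, even for immersions. The proof combines a vanishing theorem in functor homology with the nilpotence theorem.
\end{abstract}
\maketitle

\section{Main theorems}\label{intro}

We prove two embedding theorems for {\it 2-torsion-free} manifolds, by which we mean closed smooth manifolds whose integral homology has no element of order 2. Write $\al(n)$ for the sum of the binary digits of $n$, and let
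$$\al^*(n)=\min\{\al(n+i):0\le i<\al(n)\}.$$

\begin{thm}\label{main}
For each $\eps>0$ there is an integer $A$ such that, if $\al^*(n)\ge A$, then every 2-torsion-free $n$-manifold embeds in $\R^m$ for all $m\ge 2n-(2-\eps)\al^*(n)$.
\end{thm}

\begin{thm}\label{exact}
If $n\ge4$, then every 2-torsion-free $n$-manifold embeds in $\R^{2n-\al^*(n)+1}$.
\end{thm}

We have $\al^*(n)=\al(n)$ if $n$ is divisible by a power of 2 which is at least $\al(n)$, and $\al^*(n)\sim\al(n)$ on a set of density 1. This leads to the following sharp result. Let $\imm(n)$, respectively $\emb(n)$, be the least $m$ such that all 2-torsion-free $n$-manifolds immerse, respectively embed, in $\R^m$.

\begin{cor}\label{sharp}
As $n\to\infty$ in a set of density $1$, both $\imm(n)$ and $\emb(n)$ equal
$$2n-(2+o(1))\al(n).$$
\end{cor}

All three statements are deduced in Section \ref{numsec} from a more precise one. Let $S$ be the 2-local sphere spectrum and $I$ the fiber of the unit $S\to MU_{(2)}$. Define $g(c)$ to be the least $s\ge0$ for which $I^{\w(s+1)}\to S\to\tau_{\le c}S$ is null. Since $I$ has no cells below dimension 1, we have $g(c)\le c$. The nilpotence theorem \cite{DHS}, in a form due to Hopkins and Smith and proved in \cite{Mat}, gives
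\begin{equation}\label{nilp} g(c)=o(c).\end{equation}

\begin{thm}\label{tech}
Suppose that $q\ge1$, $n\ge2q+3$, $s\ge g(q-1)$, and
$$2\al(n+i)\ge q+s+2\quad\text{for }0\le i\le s+1.$$
Then every 2-torsion-free $n$-manifold embeds in $\R^{2n-q}$.
\end{thm}

\noindent The proof of Theorem \ref{tech} occupies Sections \ref{techsec}, \ref{twistsec}, and \ref{wilsec}.

We next compare these results with earlier work. For arbitrary manifolds, the basic theorem is Cohen's.

\begin{thm} $(\cite{Coh})$\label{cohen}
Every closed smooth $n$-manifold with $n>1$ immerses in $\R^{2n-\al(n)}$.
\end{thm}

\noindent Products of real projective spaces show that this is optimal. The {\it embedding conjecture} asserts that every closed smooth $n$-manifold embeds in $\R^{2n-\al(n)+1}$. It holds up to cobordism by \cite{Br}, but no proof has been published; see the survey \cite{Coh2}. Our theorems establish it for 2-torsion-free manifolds whenever $\al^*(n)=\al(n)$ and $n\ge4$, and also, with a large margin, for almost all $n$. We make no use of Theorem \ref{cohen}.

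The most studied 2-torsion-free manifold is $CP^k$. Davis \cite{Dav} tabulates its immersion dimension, with a few gaps, for $\al(k)\le8$. For large $\al(k)$, the bounds which he records are the following, up to two dimensions.

\begin{thm} $(\cite{SS},\ \cite{Mil},\ \cite{Muk})$\label{cp}
There is no immersion of $CP^k$ in $\R^{4k-2\al(k)-1}$, and there is an embedding of $CP^k$ in $\R^{4k-\al(k)}$.
\end{thm}

\noindent Theorem \ref{main} says that for almost all $k$ the first of these bounds is asymptotically the true one, and that no other 2-torsion-free manifold of the same dimension is substantially harder to embed. It applies, for example, to complex flag manifolds, smooth projective toric varieties, and smooth projective complete intersections.

Our argument has three limitations. It does not cover manifolds with 2-torsion, even weakly complex ones. It gives little when $n$ lies just below a high power of 2, since $\al^*(n)$ is then small. Finally, we obtain no explicit value for $A$, because it comes from (\ref{nilp}).

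Several of the ingredients have a history. Stable cohomotopy Euler classes were applied to immersions of projective spaces by Crabb \cite{Crabb}. Burklund \cite{Bur} used (\ref{nilp}) to convert information about the Adams--Novikov $E_2$-term into a bound in homotopy, and we use it in the same spirit. The stabilization argument in Section \ref{wilsec} goes back to Dold and Puppe \cite{DP}, and its input is the work of Wilson and Ravenel \cite{Wil,RW}. What is new is Proposition \ref{key}, which forces the $MU$-theoretic obstruction to vanish coherently, simply because it is natural.

\section{Proof of Theorem \ref{tech}}\label{techsec}

We use the language of $\infty$-categories. Spectra are localized at 2, homology has coefficients in $\Zt$, and abelian groups are identified with their Eilenberg--Mac Lane spectra. A spectrum is $c$-connective if its homotopy vanishes below degree $c$. We will often use the fact that if a connective spectrum $E$ has free homology of finite type, then its Atiyah--Hirzebruch spectral sequence for $MU$ collapses, the differentials being torsion. In that case $MU\w E$ is a free $MU$-module on a basis of $H_*E$.

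A $C_2$-spectrum means a spectrum with an action of $C_2$. The group acts on $E\w E$ by interchange, and $\sigma$ is the sign representation. For a $C_2$-spectrum $V$ and $k\ge0$, the Tate construction lies in a cofiber sequence
\begin{equation}\label{norm}
(S^{k\sigma}\w V)_{hC_2}\to(S^{k\sigma}\w V)^{hC_2}\to V^{tC_2}.
\end{equation}
The Tate diagonal $\delta:E\to(E\w E)^{tC_2}$ is natural in the spectrum $E$, and on a sphere it is induced by the diagonal map \cite[III.1]{NS}.

A {\it pair} $(K,X)$ consists of a finite complex $K$ and a local system $X$ of connective spectra on $K$. A morphism $(K,X)\to(K',X')$ is a map $f:K\to K'$ together with a map $X\to f^*X'$. We have functors on pairs
$$\Th=\colim_KX,\qquad \Phi=\tau_{\ge n}\Th,\qquad W=\colim_K(X\w X),\qquad N=\Th\w\Th.$$
The diagonal of $K$ induces a $C_2$-map $W\to N$. Let $F'$ be its fiber, and let
$$F=W\times_N(\Phi\w\Phi).$$
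The cofiber of $F'\to F$ is $2n$-connective. Applying $\delta$ to each fiber of $X$ gives a map $\Th\to W^{tC_2}$, which by naturality lifts $\delta:\Th\to N^{tC_2}$. Together with the Tate diagonal of $\Phi$, it defines a natural transformation
$$e:\Phi\to F^{tC_2}.$$

We need three categories.
\begin{itemize}
\item $\cT$ consists of the connected finite complexes with free $\Zt$-homology.
\item $\cE$ is the full subcategory of spectra on the finite type wedges of spectra $\Sigma^{2i}MU$, $i\ge0$.
\item $\cC$ is the full subcategory of pairs $(K,X)$ such that $K\in\cT$ and $X$ is equivalent to a constant system with value in $\cE$.
\end{itemize}
The morphisms of $\cC$ need not be constant. Between constant systems, they are the maps $K\to K'\times\Map(X,X')$. Since $K$ is connected, passage to a fiber defines a functor from $\cC$ to the homotopy category $h\cE$, and we denote the fiber also by $X$.

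The following result will be proved in Section \ref{twistsec}. In it, $C_2$ acts trivially on $R$.

\begin{prop}\label{key}
Suppose $\al(m)\ge a\ge1$, and let $w=2a-2$. Let $R\in\cE$, and let $V$ be either $W$ or $N$. Then, for every $j$, the spectrum of natural transformations
$$\pi_m\Th\longrightarrow\pi_j\bigl((\tau_{\le w}(R\w V))^{tC_2}\bigr)$$
of spectrum-valued functors on $\cC$ is contractible.
\end{prop}

Assuming this, we prove Theorem \ref{tech}. We may suppose that the manifold $M$ is connected. Let $a$ be the minimum of $\al(n+i)$ for $0\le i\le s+1$, and let $w=2a-2$. Then $q+s\le w<2n$.

Let $S^\nu$ be the stable normal spherical fibration of $M$, of virtual dimension 0. By Atiyah duality, $\Th(M,S^\nu)=\Sigma^nD(M_+)$, and the unit gives a class $x\in\pi_n\Phi(M,S^\nu)$. Having no 2-torsion, $M$ is orientable and its Thom spectrum has free homology. Hence $S^\nu$ is $MU$-orientable. If we set
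$$R^\bullet=MU^{\w(\bullet+1)}\quad\text{and}\quad X^\bullet=R^\bullet\w S^\nu,$$
it follows that $(M,X^\bullet)$ is a cosimplicial object of $\cC$.

For a connective spectrum $R$, let
$$F_R=\fib\bigl(\tau_{\le w}(R\w W)\to\tau_{\le w}(R\w N)\bigr).$$
Since $w<2n$, there is a natural map $R\w F\to F_R$. Its restriction $R\w F'\to F_R$ has $w$-connective fiber. Using the partial totalization $\Tot_s$, we obtain a $C_2$-map
\begin{equation}\label{G}F(M,S^\nu)\to G:=\Tot_sF_{R^\bullet}(M,X^\bullet).\end{equation}
Recall that $\Tot_s$ is a finite limit, and lowers connectivity by at most $s$.

\begin{lem}\label{dies}
The image of $e(x)$ in $\pi_n(G^{tC_2})$ is zero.
\end{lem}

\begin{proof}
Let $Z_R^V=\tau_{\le n+s+1}\bigl((\tau_{\le w}(R\w V))^{tC_2}\bigr)$ and $Z_R=\fib(Z_R^W\to Z_R^N)$. The space of natural transformations $\Phi\to Z_R^V$ is unchanged if both functors are truncated to the degrees from $n$ to $n+s+1$. By Proposition \ref{key} and induction over the two finite Postnikov towers, this space is contractible on $\cC$ whenever $R\in\cE$. Taking limits, we find that every natural transformation $\Phi\to\Tot Z_{R^\bullet}$ on $\cC$ is null. Apply this to the transformation induced by $e$, evaluate on $(M,X^\bullet)$, and restrict to the diagonal of the resulting bicosimplicial spectrum. We conclude that $e(x)$ maps to zero in $\pi_n\Tot_sZ_{R^\bullet}(M,X^\bullet)$.

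The fiber of $F_R^{tC_2}\to Z_R$ is $(n+s+1)$-connective. Therefore the fiber of $G^{tC_2}\to\Tot_sZ_{R^\bullet}(M,X^\bullet)$ is $(n+1)$-connective, and this map is injective on $\pi_n$.
\end{proof}

In the rest of this section, functors written without an argument are evaluated at $(M,S^\nu)$.

\begin{lem}\label{split}
The map $\tau_{\le q-1}F\to\tau_{\le q-1}G$ induced by $(\ref{G})$ has an equivariant left inverse.
\end{lem}

\begin{proof}
Let $G'=\Tot_s(R^\bullet\w F'(M,X^\bullet))$. The fiber of $G'\to G$ is $(w-s)$-connective, and $w-s\ge q$. So it suffices to prove the statement for $F'\to G'$. We have
$$R^\bullet\w F'(M,X^\bullet)=R^\bullet\w(R^\bullet\w R^\bullet)\w F'.$$
Since $R^\bullet$ is a cosimplicial $E_\infty$-ring, multiplication gives an equivariant map under $F'$
$$G'\to(\Tot_sR^\bullet)\w F'=(S/I^{\w(s+1)})\w F'.$$
Since $s\ge g(q-1)$, the last spectrum maps, under $F'$, to $(\tau_{\le q-1}S)\w F'$. Now $F'$ is connective, because $\pi_0W\to\pi_0N$ is onto. Hence $F'\to(\tau_{\le q-1}S)\w F'$ becomes an equivalence after applying $\tau_{\le q-1}$.
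\end{proof}

By Lemmas \ref{dies} and \ref{split}, $e(x)$ vanishes in $(\tau_{\le q-1}F)^{tC_2}$, and so it lifts to $(\tau_{\ge q}F)^{tC_2}$. Let $k=n-q$. Then $(S^{k\sigma}\w\tau_{\ge q}F)_{hC_2}$ is $n$-connective, and (\ref{norm}) shows that $e(x)$ comes from a class $y\in\pi_n(S^{k\sigma}\w F)^{hC_2}$. Consider the equivariant composite
$$\gamma:S^n\subset S^{n+(n+k)\sigma}=S^{k\sigma}\w S^n\w S^n\xrightarrow{1\w x\w x}S^{k\sigma}\w\Phi\w\Phi.$$
Both $\gamma$ and the image of $y$ map to $\delta(x)\in\pi_n(\Phi\w\Phi)^{tC_2}$. They are therefore equal, since $\pi_n(S^{k\sigma}\w\Phi\w\Phi)_{hC_2}=0$. As $F$ is the fiber of $\Phi\w\Phi\to N/W$, it follows that $\gamma$ maps to zero in $\pi_n(S^{k\sigma}\w N/W)^{hC_2}$.

Let $M^*$ be the complement in $M\times M$ of an invariant open tubular neighborhood of the diagonal. By equivariant Atiyah duality, the cofiber sequence $M^*_+\to(M\times M)_+\to M^{TM\ot\sigma}$ is dual to the desuspension by $n+n\sigma$ of $W\to N\to N/W$. Under this duality $x\w x$ is the unit. Thus, with $m=n+k=2n-q$, we have shown that the Euler class
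$$M^*_+\to S^0\subset S^{m\sigma}$$
is stably equivariantly null at 2. It is also stably null after inverting 2, since $S^0\to S^\sigma$ then vanishes as a map of spectra with $C_2$-action and $M^*$ is free. Since $\dim M^*<2(m-1)$, the vanishing of this class implies that there is an equivariant map $M^*\to S^{m-1}$ \cite[II.4]{CJ}. Haefliger's theorem \cite{Hae} states that such a map yields a smooth embedding of $M$ in $\R^m$ if $2m\ge3(n+1)$. That inequality is our hypothesis $n\ge2q+3$, and Theorem \ref{tech} follows.

\section{Proof of Proposition \ref{key}}\label{twistsec}

Let $\Psi$ be a covariant and $P$ a contravariant functor from a small $\infty$-category $\cD$ to spectra. Their homotopy coend $\Psi\ot_\cD P$ preserves colimits in $P$, and satisfies
$$\Psi\ot_\cD\Sigma^\infty_+\Map(-,D)=\Psi(D).$$
If $P$ takes values in abelian groups, with Pontryagin dual $P^\vee$, then the spectrum of natural transformations $\Psi\to P^\vee$ is the Brown--Comenetz dual of $\Psi\ot_\cD P$. So our task is to show that certain coends vanish. The binary digits enter through the following untwisted statement, whose proof is postponed to Section \ref{wilsec}.

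\begin{prop}\label{weight}
If $\al(m)>\sum\lceil d_i/2\rceil$, then $H_m\ot_\cT(H^{d_1}\ot\cdots\ot H^{d_r})=0$.
\end{prop}

Two constructions will be used both here and there. First, let $S^l_\bullet$ be the simplicial set $\Delta^l/\partial\Delta^l$. For a connective spectrum $E$ we have $|\Omega^\infty(E\w S^l_\bullet)|\simeq\Omega^\infty\Sigma^lE$, and hence, naturally in $E$,
\begin{equation}\label{BD}
E\simeq\colim_l\Sigma^{-l}|\Sigma^\infty\Omega^\infty(E\w S^l_\bullet)|.
\end{equation}
Second, write $H=H\Zt$ and $L=\pi_*MU=\Zt[x_1,x_2,\ldots]$. Fix an augmented simplicial $MU$-module $Y_\bullet\to H$, with each $Y_p$ a free module lying in $\cE$, such that $\pi_*Y_\bullet$ is a resolution of $\Zt$. The bar construction $B(MU,S[x_1,x_2,\ldots],S)$ is an example. If $E$ is connective with free homology of finite type, then $MU\w E$ is free, and so
\begin{equation}\label{res}
|\tau_{\ge0}\Hom(E,\Sigma^dY_\bullet)|\simeq\tau_{\ge0}\Hom(E,\Sigma^dH)\quad\text{and}\quad|\pi_m(E\w Y_\bullet)|\simeq H_m(E).
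\end{equation}
Here $\Hom$ denotes the function spectrum.

Say that an additive contravariant functor $B$ from $h\cE$ to $\Zt$-modules has {\it level} $\le t$ if it vanishes on $(2t+2)$-connective objects. For example, $B_t(X)=H^{2t}(X)$ has level $\le t$.

\begin{lem}\label{twist}
Let $P=H^{d_1}\ot\cdots\ot H^{d_r}$ and $p=\sum\lceil d_i/2\rceil$. If $B$ has level $\le t$ and $\al(m)>p+t$, then
$$\pi_m\Th\ot_\cC\bigl(P(K)\ot B(X)\bigr)=0.$$
\end{lem}

\begin{proof}
Call a contravariant functor on $\cC$ {\it negligible} if its coend with $\pi_m\Th$ is zero. Negligible functors are closed under colimits, desuspension, and extensions. We argue by induction on $t$, for all $P$ at once. If $t=-1$, then $B=0$.

{\it Step 1.} For $Y\in\cE$ and any contravariant functor $P'$ from $\cT$ to spectra, there is a natural equivalence
\begin{equation}\label{eval}
\pi_m\Th\ot_\cC\bigl(P'\w\tau_{\ge0}\Hom(\Th,Y)\bigr)\simeq\pi_m((-)_+\w Y)\ot_\cT P'.
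\end{equation}
Both sides preserve colimits in $P'$, so we may take $P'=\Sigma^\infty_+\Map(-,K')$. The constant pair $(K',Y)$ represents the functor $\Map(K,K')\times\Map(\Th(K,X),Y)$. By (\ref{BD}), the left side is therefore
$$\colim_l\Sigma^{-l}|\pi_m(K'_+\w Y\w S^l_\bullet)|.$$
This equals $\pi_m(K'_+\w Y)$, since that group is an additive functor of $Y$, and (\ref{eval}) follows.

Let $U=\tau_{\ge0}\Hom(\Th,\Sigma^{2t}H)$. Applying (\ref{eval}) to $\Sigma^{2t}Y_\bullet$ and using both parts of (\ref{res}), we get
$$\pi_m\Th\ot_\cC(P\w U)\simeq H_{m-2t}\ot_\cT P.$$
This is zero if $m<2t$. Otherwise $\al(m-2t)\ge\al(m)-t>p$, and it is zero by Proposition \ref{weight}. So $P\w U$ is negligible, and hence so is $P\w_HU=|P\w H^{\w\bullet}\w U|$.

{\it Step 2.} The homotopy groups of $U$ are $H^j(\Th)$ for $0\le j\le2t$. Filter each of them by the skeleta of $K$. This gives $U$ a natural finite filtration whose layers are suspensions of the functors $H^d(K)\ot B_i(X)$ with $d+2i\le2t$, each occurring once. If $i<t$, then $(P\ot H^d)\ot B_i$ is negligible by induction, since $\lceil d/2\rceil+i\le t$. The only other layer has $i=t$ and $d=0$. Thus $P\ot B_t$ is negligible.

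{\it Step 3.} Let $B$ have level $\le t$, and let $C=B(\Sigma^{2t}MU)$. Functoriality gives a natural homomorphism $MU^{2t}(X)\ot C\to B(X)$. Since $MU\w X$ is free, $MU^{2t}(X)\to H^{2t}(X)$ is onto, and each map in its kernel factors through
$$(x_i):\bigvee_{i\ge1}\Sigma^{2t+2i}MU\to\Sigma^{2t}MU.$$
As $B$ vanishes on this wedge, we obtain a natural map $B_t\ot C\to B$. It is an isomorphism on $\Sigma^{2t}MU$, hence on all $2t$-connective objects of $\cE$. Its kernel and cokernel therefore have level $\le t-1$. Now $P\ot B_t\ot C$ is negligible by Step 2 and a free resolution of $C$, and tensoring with $P$ is exact. By induction, $P\ot B$ is negligible.
\end{proof}

To apply Lemma \ref{twist}, we must filter the target in Proposition \ref{key}.

\begin{lem}\label{filt}
Let $\cD$ be the category of spectra or of $C_2$-spectra, and $J$ an additive functor from $h\cD$ to $\Zt$-modules. Suppose $K\in\cT$, and that $E\in\cD$ admits an $MU$-module structure in $\cD$. Then the images $J_d$ of the groups $J(K^{(d)}_+\w E)$ in $J(K_+\w E)$ satisfy
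$$J_d/J_{d-1}\cong H_d(K)\ot J(\Sigma^dE).$$
This is natural for the maps $K_+\w E\to K'_+\w E'$ defined by maps $K\to K'\times\Map(E,E')$.
\end{lem}

\begin{proof}
Let $C_d$ be the cellular $d$-chains of $K$. Consider the sequence
$$J(K^{(d-1)}_+\w E)\to J(K^{(d)}_+\w E)\to C_d\ot J(\Sigma^dE).$$
We claim that it is exact, that its image is $(\text{cycles})\ot J(\Sigma^dE)$, and that the resulting surjection from this image to $J_d/J_{d-1}$ has kernel $(\text{boundaries})\ot J(\Sigma^dE)$. If $E=MU$ and $J=\pi_*$, this expresses the collapse of the Atiyah--Hirzebruch spectral sequences of $K$ and its skeleta, all of which have free homology. In that case every kernel, image, and cokernel involved is a free $L$-module, so the maps split in the homotopy category of free $MU$-modules. The claim is thus preserved by the additive functor $J(-\w_{MU}E)$.

For naturality, take $K\to K'$ to be cellular. The induced map $C_d\ot J(\Sigma^dE)\to C'_d\ot J(\Sigma^dE')$ is the tensor product of the cellular chain map with the map defined by any one fiber, because $K$ is connected.
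\end{proof}

We now prove Proposition \ref{key}. If $V=W$, apply Lemma \ref{filt} to $C_2$-spectra, with $E=R\w X\w X$ and $J(E)=\pi_j((\tau_{\le w}E)^{tC_2})$. The $MU$-module structure comes from $R$. If $V=N$, apply it to spectra, with $E=X$ and $J(E)=\pi_j((\tau_{\le w}(R\w E\w E))^{tC_2})$. This $J$ is additive, because truncations of induced $C_2$-spectra are induced and so have trivial Tate construction.

In either case the target functor has a natural finite filtration with quotients $H_d(K)\ot A_d(X)$ for $0\le d\le w$. Here
$$A_d(X)=\pi_j\bigl((\tau_{\le w}(R\w S^{\rho}\w X\w X))^{tC_2}\bigr),$$
where $\rho=d$ if $V=W$ and $\rho=d+d\sigma$ if $V=N$. The functor $A_d$ is additive, for the reason just given. It takes finite values, and it vanishes if $X$ is $(w-d+1)$-connective. Hence $A_d^\vee$ has level $\le\lfloor(w-d)/2\rfloor$, and $H_d\ot A_d$ is the Pontryagin dual of $H^d\ot A_d^\vee$. Since
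$$\lceil d/2\rceil+\lfloor(w-d)/2\rfloor=a-1<\al(m),$$
Lemma \ref{twist} shows that the spectrum of natural transformations from $\pi_m\Th$ to each quotient is contractible. Proposition \ref{key} follows.

\section{Proof of Proposition \ref{weight}}\label{wilsec}

Say that a contravariant functor $P$ from $\cT$ to spectra has {\it weight} $\le p$ if $H_m\ot_\cT P=0$ whenever $\al(m)>p$. We have
$$H_m\ot_\cT(P\w P')\simeq\bigoplus_{i+j=m}(H_i\ot_\cT P)\w_H(H_j\ot_\cT P'),$$
since both sides preserve colimits in each variable, and they agree on representable functors by the K\"unneth theorem. As $\al(i+j)\le\al(i)+\al(j)$, bounds on weights add under $\w$. By the bar construction, they also add under $\w_H$. It therefore suffices to show that $H^d$ has weight $\le\lceil d/2\rceil$.

Let $T_d(K)=\tau_{\ge0}\Hom(K_+,\Sigma^dH)$. In view of the cofiber sequence $\Sigma T_{d-1}\to T_d\to H^d$, we need only prove that
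\begin{equation}\label{Td}T_d\text{ has weight }\le\lceil d/2\rceil.\end{equation}
The functor $T_0$ is constant, and has weight 0 because $\cT$ contains the point.

For larger $d$ we use the spaces $\underline{MU}_d=\Omega^\infty\Sigma^dMU$. For $d\ge2$, Wilson \cite{Wil} proved that $H_*(\underline{MU}_d)$ is polynomial on even-dimensional generators if $d$ is even, and exterior on odd-dimensional generators if $d$ is odd. For even $d$, the bar spectral sequence shows that suspension identifies the indecomposables $QH_j(\underline{MU}_d)$ and $QH_{j+1}(\underline{MU}_{d+1})$.

Let $\mu$ be the universal formal group law over $L$, let $b(x)=\sum_{i\ge1}b_ix^i$, and put
$$\cQ=L[b_1,b_2,\ldots]/\bigl(\text{coefficients of }b(x+y)-\mu(b(x),b(y))\bigr).$$
Give $b_i$ bidegree $(i,1)$ and $L_{2k}$ bidegree $(0,-k)$. Taking indecomposables in the Ravenel--Wilson description of the Hopf ring $H_*(\underline{MU}_{2*})$ \cite[\S4]{RW} gives isomorphisms
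\begin{equation}\label{RW}QH_{2j}(\underline{MU}_{2c})\cong\cQ^{j,c}\qquad(c\ge1)\end{equation}
which are compatible with the action of $L$.

\begin{lem}\label{tor}
The group $\Tor^L_*(\cQ,\Zt)$ vanishes in bidegree $(j,c)$ if $\al(j)>c$.
\end{lem}

\begin{proof}
We show that $\cQ$ is a complete intersection; an analogous statement for $BP$ appears in \cite{RW}. Modulo the relations of lower degree, the part of $b(x+y)-\mu(b(x),b(y))$ of degree $j$ is a symmetric 2-cocycle. By Lazard's lemma \cite{Laz}, it equals $\rho_j\cdot((x+y)^j-x^j-y^j)/\eps_j$, where $\eps_j$ is 2 if $j$ is a power of 2 and is a unit otherwise. The element $\rho_j$ has bidegree $(j,1)$, and is $\eps_jb_j$ plus a polynomial in the earlier $b_i$. Eliminating those $b_j$ for which $j$ is not a power of 2, we obtain
$$\cQ=L[b_1,b_2,b_4,\ldots]/(r_1,r_2,\ldots),$$
where $r_i=2b_{2^i}+\cdots$ has bidegree $(2^i,1)$.

The elements $r_1,\ldots,r_h$ lie in the regular ring $\Zt[x_1,\ldots,x_{2^h-1}][b_1,b_2,b_4,\ldots,b_{2^h}]$. We claim that any prime $\mathfrak p$ of this ring which contains them has height at least $h$. Let $v_u$ be the coefficient of $x^{2^u}$ in $[2](x)=\mu(x,x)$. Then $v_0=2$, and $v_1,\ldots,v_h$ may be taken among the polynomial generators $x_i$. The claim is clear if $\mathfrak p$ contains $v_0,\ldots,v_h$. Otherwise let $u$ be least with $v_u\notin\mathfrak p$.

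If $u=0$, the claim holds because the $r_i$ become polynomial generators when 2 is inverted. If $u>0$, then modulo $\mathfrak p$ we have $[2](x)=v_ux^{2^u}+\cdots$ and
$$[2](b(x))\equiv b(2x)\equiv0\pmod{x^{2^h+1}}.$$
So $b_j\in\mathfrak p$ for $j\le2^{h-u}$. Thus $\mathfrak p$ contains the regular sequence
$$v_0,\ldots,v_{u-1},\ b_1,b_2,b_4,\ldots,b_{2^{h-u}}$$
of length $h+1$, which proves the claim.

A regular ring is Cohen--Macaulay, so the Koszul complex on $r_1,\ldots,r_h$ has no higher homology. By flat base change and passage to the limit, the Koszul complex on all the $r_i$ is an $L$-free resolution of $\cQ$. It has a basis of monomials in elements of bidegrees $(2^i,1)$. Such a monomial can have bidegree $(j,c)$ only if $j$ is a sum of $c$ powers of 2, which requires $\al(j)\le c$.
\end{proof}

We now prove (\ref{Td}) for $d\ge1$. Let $E_\bullet=\Sigma^dY_\bullet$ if $d\ge2$, and let $E_\bullet$ be the constant simplicial spectrum $\Sigma H$ if $d=1$. Let $Q_j$ be the simplicial free module $QH_j(\Omega^\infty E_\bullet)$. Then
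\begin{equation}\label{acyc}Q_j\text{ is acyclic if }\al(j)>\lceil d/2\rceil.\end{equation}
Indeed, if $d=2c$, then $Q_j=0$ for odd $j$, while (\ref{RW}) identifies $Q_{2j}$ with the part of $\cQ\ot_L\pi_*Y_\bullet$ in bidegree $(j,c)$. So Lemma \ref{tor} applies. The case of odd $d\ge3$ follows by suspension, as $\al(2j+1)=\al(j)+1$. If $d=1$, only $Q_1$ is nonzero.

Each space $\Omega^\infty(E_p\w S^l_k)$ is the localization of a weak product of Wilson's spaces, or of circles. The finite skeleta of the unlocalized spaces lie in $\cT$, and the localizations and weak products are obtained from them by filtered colimits. So the coend of $H_m$ with the functor represented by such a space is its $m$th homology group. By (\ref{BD}) and (\ref{res}),
\begin{equation}\label{stab}
H_m\ot_\cT T_d\simeq\colim_l\Sigma^{-l}|\widetilde H_m(\Omega^\infty(E_\bullet\w S^l_\bullet))|,
\end{equation}
where we take the diagonal of the bisimplicial module.

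Suppose $\al(m)>\lceil d/2\rceil$. We will show that the realization in (\ref{stab}) is $2l$-connective, so that the colimit is zero. Filter the homology algebras by powers of the augmentation ideal. In degree $m$ this filtration is finite, and its layers are sums of the simplicial modules
\begin{equation}\label{terms}\bigotimes_j\Lambda^{k_j}\bigl(Q_j\ot\widetilde{\mathbb Z}S^l_\bullet\bigr),\qquad\sum jk_j=m.\end{equation}
Here $\Lambda^k$ denotes the symmetric power if $d$ is even and the exterior power if $d$ is odd.

Each factor with $k_j>0$ vanishes in simplicial degrees less than $l$. If there are at least two such factors, (\ref{terms}) is $2l$-connective by the Eilenberg--Zilber theorem. The same holds for a single factor $\Lambda^k$ when $k$ is not a power of 2. For then some $\binom ki$ with $0<i<k$ is odd, making $\Lambda^k$ a natural retract of $\Lambda^i\ot\Lambda^{k-i}$. There remains a single factor with $m=jk$ and $k$ a power of 2. Then $\al(j)=\al(m)$, and by (\ref{acyc}) the simplicial free module $Q_j\ot\widetilde{\mathbb Z}S^l_\bullet$ is acyclic, hence simplicially contractible. Since $\Lambda^k$ preserves simplicial homotopies, this term is contractible too. This proves (\ref{Td}), and with it Proposition \ref{weight}.

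\section{Evaluation of the numerical conditions}\label{numsec}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\eps<1$. Let $a=\al^*(n)$, $q=2a-\lfloor\eps a\rfloor$, and $s=\lfloor\eps a\rfloor-2$. Then $q+s+2=2a$ and $s+1<\al(n)$, so the displayed condition of Theorem \ref{tech} holds. If $a$ is large enough, then $g(q-1)\le g(2a)\le s$ by (\ref{nilp}), and $n\ge2^a-1\ge2q+3$. The conclusion follows, since $q\ge(2-\eps)a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Let $a=\al^*(n)$. If $a=1$, this is Whitney's embedding theorem. Otherwise take $q=a-1$ and $s=a-2$. Then $s\ge g(q-1)$, $s+1<\al(n)$, and $q+s+2<2a$. Also $n\ge2\al(n)+1\ge2q+3$, since $n\ge4$. So Theorem \ref{tech} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
Let $k=\lfloor n/2\rfloor$. One of $CP^k$ and $CP^k\times S^1$ is a 2-torsion-free $n$-manifold containing $CP^k$. By Theorem \ref{cp},
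$$\emb(n)\ge\imm(n)\ge4k-2\al(k)=2n-2\al(n).$$

For the upper bound, consider the integers $n$ having $r$ binary digits, and let $l=\lceil\log_2r\rceil$. For large $r$, all but a fraction $2^{-l}$ of them have a 0 in one of the positions $l,\ldots,2l-1$. For such an $n$, adding an integer $i<\al(n)\le2^l$ changes no digit in a position $\ge2l$, and hence $\al^*(n)\ge\al(n)-2l$. Also $\al(n)\ge r/3$ for all but a fraction $o(1)$ of these integers. Thus $\al^*(n)\sim\al(n)\to\infty$ on a set of density 1, and Theorem \ref{main} gives $\emb(n)\le2n-(2-o(1))\al(n)$ on this set.
\end{proof}

\end{document}
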